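\documentclass[11pt]{scrartcl}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\mb}{mb}
\DeclareMathOperator{\lag}{lag}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tl}{tl}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Approximation Threshold for Fitting Tree Metrics in the Maximum Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given pairwise distances between $n$ objects, we look for a weighted tree whose path lengths deviate from them as little as possible in the maximum norm. Agarwala, Bafna, Farach, Paterson and Thorup \cite{ABFPT99} showed that the least error can be approximated within a factor of $3$, and that every factor below $9/8$ is NP-hard. We show that the threshold for quasi-polynomial algorithms is $3/2$.

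More precisely, for every fixed $\delta>0$ the factor $3/2-\delta$ is NP-hard, while the factor $3/2+\delta$ can be achieved in time $n^{O(\log n)}$. In polynomial time we achieve $2+\delta$. The algorithms resemble the minimally blocking strategies that Kaiser, Kreutzer, Rabinovich and Siebertz \cite{KKRS14} introduced for cops and robber games.

A related strategy approximates the tree-length of a graph within a factor of $2$ in polynomial time. This improves the factor $3$ of Dourisboure and Gavoille \cite{DG07}.
\end{abstract}

\section{Introduction}

Trees are among the simplest structures that can explain a table of distances. In phylogenetics the table records how much species differ from each other, and the tree is a hypothesis about their history. In algorithm design, replacing a metric by a tree often turns a hard problem into an easy one. Measured distances rarely come from a tree exactly, so one asks for the tree that fits them best. This is known as the \emph{numerical taxonomy} problem. It goes back at least to Cavalli-Sforza and Edwards \cite{CE67}.

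The difficulty of the problem depends on how the fit is measured. For the sum of the errors, Ailon and Charikar \cite{AC11} gave a polylogarithmic approximation, and Cohen-Addad, Das, Kipouridis, Parotsidis and Thorup \cite{CDKPT21} obtained a constant factor. We are concerned with the largest error. Here Farach, Kannan and Warnow \cite{FKW95} solved the problem exactly for ultrametrics, in which all objects have the same distance from a root. For general trees, Agarwala, Bafna, Farach, Paterson and Thorup \cite{ABFPT99} gave a $3$-approximation, first presented in 1996. They also proved that approximation within a factor below $9/8$ is NP-hard. Chepoi and Fichet \cite{CF00} later found a simpler derivation of the factor $3$.

To our knowledge, neither bound has been improved since, and the position of the threshold between $9/8$ and $3$ has remained open. The reason for the factor $3$ is easy to describe. The algorithm takes one object as the root and trusts the given distances from it. Each of these \emph{heights} may be wrong by the optimal error, so a pair of objects suffers from two wrong heights as well as from its own error. When the tree has to be a path, H{\aa}stad, Ivansson and Lagergren \cite{HIL03} correct the heights by solving an instance of 2-SAT and obtain the factor $2$. In a general tree, whether a choice of heights is feasible depends on arbitrarily long chains of objects, and it is no longer a condition on pairs.

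Our approach has an analogue in graph searching. In their work on the DAG-width game, Kaiser, Kreutzer, Rabinovich and Siebertz \cite{KKRS14} divide the cops into \emph{chasers}, which make progress, and \emph{guards}, which protect it. They keep the chasers of a given strategy and replace its guards by a canonical \emph{minimal blocker}. This blocker is no more expensive than the guards it replaces, and it changes monotonically as the play goes on. Our method has a similar structure. The heights take the role of the chasers, and the levels at which the tree branches take the role of the guards. The minimal blocker is then essentially the subdominant ultrametric already used in \cite{ABFPT99,CF00}. The new point is to use it repeatedly. As long as our heights stay below those of an unknown optimal tree, so do our branching levels. A pair that comes out much too close therefore proves that \emph{both} of its heights are too small. We can advance them, and no move ever has to be taken back.

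In this paper we locate the threshold at $3/2$. The strategy just described halves the cost of wrong heights, which gives a $(2+\delta)$-approximation in polynomial time. We then show that the initial uncertainty about the heights can be halved as well. Every optimal tree has a root whose heights can be estimated twice as precisely, by averaging over $O(\log n)$ objects. The proof combines the minimax theorem with the sparse strategies of Alth\"ofer \cite{Alt94} and of Lipton and Young \cite{LY94}. Together, the two steps give a $(3/2+\delta)$-approximation in time $n^{O(\log n)}$. In the other direction, every factor below $3/2$ is NP-hard, even if the input is a metric. Thus $3/2$ is the exact limit of NP-hardness, unless NP has quasi-polynomial algorithms. We do not know whether our second algorithm can be made polynomial.

We also consider the \emph{tree-length} of a graph, which measures how well it can be decomposed into bags of small diameter. Dourisboure and Gavoille \cite{DG07} introduced this parameter, approximated it within a factor of $3$ (up to an additive constant), and suggested that the factor $2$ is attainable. Lokshtanov \cite{Lok10} showed that factors below $3/2$ are NP-hard. We obtain the factor $2$ from a monotone cop strategy, again by comparing it with an optimal solution that the algorithm never sees.

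\smallskip
\noindent\textbf{Organisation.} Section~\ref{sec:prelim} fixes notation and recalls how rooted trees are described by heights and levels. The lower bound is proved in Section~\ref{sec:hard} (Theorem~\ref{thm:hard}). Both algorithms for fitting trees are developed in Section~\ref{sec:alg} (Theorem~\ref{thm:main}). Section~\ref{sec:tl} treats tree-length (Theorem~\ref{thm:tl}).

\section{Preliminaries}\label{sec:prelim}

Throughout, $X$ is a set of $n\ge2$ \emph{points}. Inequalities between functions are meant pointwise. Running times count arithmetic operations and comparisons. All numbers computed by our algorithms are rationals of polynomial length.

\paragraph{Fitting trees}
A \emph{distance matrix} is a symmetric function $D\colon X\times X\to\mathbb{Q}_{\ge0}$ with $D(x,x)=0$ for all $x$. It need not satisfy the triangle inequality. A \emph{tree over $X$} is a finite tree $T$ with non-negative edge lengths, together with a map that puts every point on a node. A node may carry any number of points, including none. We regard edges as intervals, and a \emph{location} is a node or a position on an edge. Distances in $T$ are denoted by $d_T$.

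\begin{definition}
The \emph{error} of $T$ is $\max_{x,y\in X}|d_T(x,y)-D(x,y)|$. The least error of a tree over $X$ is denoted by $\opt(D)$. A \emph{$c$-approximation} is a tree of error at most $c\cdot\opt(D)$.
\end{definition}

A tree is \emph{reduced} if all nodes have degree at most three and every node of degree at most two carries a point. Every tree can be made reduced without changing the distances between points: delete empty leaves, suppress empty nodes of degree two, and split nodes of high degree using edges of length zero. There are finitely many shapes of reduced trees, and for each shape the best edge lengths are given by a linear program. Hence $\opt(D)$ is attained.

\paragraph{Heights and levels}
Choose a location $\rho$ of $T$ as the root. The \emph{height} of a point $x$ is $h_\rho(x)=d_T(\rho,x)$. We write $h$ if the root is clear. For $x\ne y$ let $\lambda(x,y)$ be the length of the common part of the paths from $\rho$ to $x$ and to $y$. Then
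\begin{equation}\label{eq:dist}
d_T(x,y)=h(x)+h(y)-2\lambda(x,y),
\end{equation}
and for all distinct $x,y,z$ we have
\begin{equation}\label{eq:level}
\lambda(x,z)\ge\min\{\lambda(x,y),\lambda(y,z)\}.
\end{equation}
A \emph{level function} is any symmetric non-negative function on pairs of distinct points that satisfies \eqref{eq:level}. The following converse is standard.

\begin{lemma}\label{lem:build}
Let $\lambda$ be a level function and let $h\colon X\to\mathbb{R}$ satisfy $h(x)\ge\lambda(x,y)$ for all $x\ne y$. Then a tree $T$ satisfying \eqref{eq:dist} for all $x\neq y$ exists and can be built in time $O(n^2)$.
\end{lemma}
\begin{proof}
Take an interval $[0,h(x)]$ for each point $x$, and put $x$ at its upper end. Identify the positions $t$ of the intervals of $x$ and $y$ whenever $t\le\lambda(x,y)$. By \eqref{eq:level} this is an equivalence relation for each $t$, and it becomes finer as $t$ grows. The result is a rooted tree in which the intervals of $x$ and $y$ share an initial segment of length exactly $\lambda(x,y)$. To build it, insert the points one at a time, letting $x$ branch off from an earlier point $y$ for which $\lambda(x,y)$ is largest.
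\end{proof}

\paragraph{Guessing the error}
We use the known approximation only to find the scale of the optimum.

\begin{theorem}[\cite{ABFPT99}]\label{thm:three}
A $3$-approximation can be computed in time $O(n^2)$.
\end{theorem}

\begin{lemma}\label{lem:guess}
Let $c\ge1$ and $0<\eta\le1$. Suppose that a procedure takes $D$ and $\eps>0$, always halts, and returns a tree of error at most $c\eps$ whenever $\eps\ge\opt(D)$. Then $O(\log(2/\eta))$ calls suffice to compute a $c(1+\eta)$-approximation.
\end{lemma}
\begin{proof}
Let $E$ be the error of the tree from Theorem~\ref{thm:three}. If $E=0$ we are done. Otherwise we maintain numbers $a\le\opt(D)$ and $b$, and a tree of error at most $cb$. We start with $a=E/3$ and $b=E$. Call the procedure with $\eps=(a+b)/2$. If it returns a tree of error at most $c\eps$, set $b=\eps$. If not, then $\eps<\opt(D)$, and we set $a=\eps$. Stop when $b-a\le\eta E/3$. Then $b\le(1+\eta)\opt(D)$.
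\end{proof}

\section{Hardness of approximation below $3/2$}\label{sec:hard}

We reduce from satisfiability of CNF formulas in which each clause is \emph{positive} or \emph{negative}, i.e.\ contains only positive or only negative literals. This problem is NP-complete. Indeed, in an arbitrary formula one can replace each literal $\neg v$ by a new variable $v'$ and add the clauses $v\vee v'$ and $\neg v\vee\neg v'$.

Each clause will be a chain of points that are close to their neighbours. In any tree such a chain has to cross every node between its two ends, and the place where it does so selects a literal.

\begin{theorem}\label{thm:hard}
For every integer $m\ge3$ it is NP-hard to distinguish metrics $D$ with $\opt(D)\le1$ from metrics with $\opt(D)\ge\frac32-\frac1m$. Hence computing a $c$-approximation is NP-hard for every $1\le c<\frac32$.
\end{theorem}
\begin{proof}
Let $\varphi$ be a formula whose clauses are non-empty and positive or negative. We take four points $t_1,t_2,t_3,t_4$, called \emph{terminals}.

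A \emph{wire} from $t_i$ to $t_j$ for a clause with $r$ literals is a sequence $p_0,\dots,p_{rm}$, where $p_0=t_i$, $p_{rm}=t_j$ and all other points are new. The pairs of consecutive points are its \emph{steps}. For $1\le k\le r$, the points $p_{(k-1)m},\dots,p_{km}$ form a \emph{segment}, which is labelled with the $k$th literal of the clause. Every step belongs to exactly one segment.

We build two copies of $\varphi$ on the same four terminals.
\begin{itemize}[noitemsep]
\item In the first copy, each positive clause gets a wire from $t_1$ to $t_2$, and each negative clause gets a wire from $t_3$ to $t_4$.
\item In the second copy, each positive clause gets a wire from $t_1$ to $t_3$, and each negative clause gets a wire from $t_2$ to $t_4$.
\end{itemize}
Within one copy, a positive wire and a negative wire have no point in common. A pair $\{p,q\}$ is a \emph{conflict} if $p$ and $q$ lie in two segments of the same copy that are labelled with complementary literals. No step is a conflict. Indeed, a step contains a non-terminal, and the only wire through this point contains both points of the step.

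Let $X$ consist of the terminals and all points of the wires. For $p\ne q$ put
\[
D(p,q)=\begin{cases}
3+2/m&\text{if $\{p,q\}$ is a step,}\\
6&\text{if $\{p,q\}$ is a conflict,}\\
5&\text{otherwise.}
\end{cases}
\]
All these values lie in $[3,6]$, so $D$ is a metric.

\smallskip
Assume first that $\varphi$ has a satisfying assignment. Take a star with four edges of length $1$ and leaves $z_1,\dots,z_4$. We give every point a location on the star, starting with $z_i$ for $t_i$. For a wire from $t_i$ to $t_j$, select one segment whose label is true, and spread its $m+1$ points evenly along the path from $z_i$ to $z_j$. The earlier points of the wire get the location $z_i$ and the later ones get $z_j$. Finally, attach each point to its location by a new edge of length $2$. Call this tree $T$.

Any two distinct points have a distance in $[4,6]$, which is within $1$ of the value $5$. The points of a step have a distance in $[4,4+2/m]$, which is within $1$ of $3+2/m$. In a conflict, one of the two segments has a false label and was not selected. Its point is therefore located at a leaf $z_i$ at which its wire ends. The other point is located on a path between two leaves different from $z_i$. So their distance lies in $[5,6]$, which is within $1$ of $6$. Hence $\opt(D)\le1$.

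\smallskip
Now let $T$ be any tree of error $E<\frac32-\frac1m$. If the $t_1$--$t_2$ path and the $t_3$--$t_4$ path of $T$ are disjoint, then the path that joins them is contained in both the $t_1$--$t_3$ path and the $t_2$--$t_4$ path. So for one of the two copies there is a node $o$ that lies between the two terminals of every wire. We consider only this copy.

The paths in $T$ that belong to the steps of a wire form a walk between its terminals, so one of them contains $o$. For each wire choose such a step and mark the label of its segment. Then every clause contains a marked literal. Suppose that complementary literals are marked, because of steps $\{p,p'\}$ and $\{q,q'\}$. Then $\{p,q\}$ and $\{p',q'\}$ are conflicts, and
\begin{align*}
12-2E&\le d_T(p,q)+d_T(p',q')\\
&\le d_T(p,o)+d_T(o,q)+d_T(p',o)+d_T(o,q')\\
&=d_T(p,p')+d_T(q,q')\ \le\ 6+4/m+2E.
\end{align*}
This gives $E\ge\frac32-\frac1m$, a contradiction. So all marked literals can be made true at once, and $\varphi$ is satisfiable.
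\end{proof}

\section{Monotone strategies for fitting trees}\label{sec:alg}

We now turn to the upper bounds.

\begin{theorem}\label{thm:main}
There are deterministic algorithms that, given a distance matrix on $n$ points and a rational $0<\delta\le1$, compute
\begin{enumerate}[(1),noitemsep]
\item a $(2+\delta)$-approximation in time $O(n^3\delta^{-1}\log(2/\delta))$, and
\item a $(\frac32+\delta)$-approximation in time $(n/\delta)^{O(\delta^{-2}\log n)}$.
\end{enumerate}
\end{theorem}

In view of Lemma~\ref{lem:guess}, we fix $D$ and a number $\eps>0$. The proof has two independent parts. Sections~\ref{sec:block} and~\ref{sec:strategy} show that if the heights of a tree of error at most $\eps$ are known to lie in given intervals of length $w$, then an error of about $\eps+w/2$ can be achieved. Intervals of length $2\eps$ are easy to obtain. Sections~\ref{sec:avg} and~\ref{sec:root} reduce their length to about $\eps$.

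\subsection{The minimal blocker}\label{sec:block}

By \eqref{eq:dist}, increasing the heights moves points apart, and increasing the levels brings them together. The task of the levels is to prevent distances from becoming too large.

\begin{definition}[Blocking]
A level function $\lambda$ \emph{blocks} a function $g\colon X\to\mathbb{R}$ if
\[
g(x)+g(y)-2\lambda(x,y)\le D(x,y)+\eps\qquad\text{for all }x\ne y.
\]
\end{definition}

Equivalently, $\lambda$ blocks $g$ if $\lambda\ge a_g$, where
\[
a_g(x,y)=\max\Bigl\{0,\ \tfrac12\bigl(g(x)+g(y)-D(x,y)-\eps\bigr)\Bigr\}.
\]
For $x\ne y$ we define the \emph{minimal blocker} of $g$ by
\[
\mb_g(x,y)=\max_{x=x_0,\dots,x_k=y}\ \min_{1\le i\le k}a_g(x_{i-1},x_i),
\]
where the maximum ranges over all paths from $x$ to $y$ in the complete graph on $X$. Up to the order of the values, this is the subdominant ultrametric (see \cite{CF00}). The maximum is attained on the path in a maximum spanning tree for $a_g$ \cite{Hu61}, so $\mb_g$ can be computed in time $O(n^2)$.

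\begin{lemma}\label{lem:mb}
The function $\mb_g$ is a level function that blocks $g$. If $g\le g'$ and $\lambda$ blocks $g'$, then $\mb_g\le\lambda$.
\end{lemma}
\begin{proof}
The union of a path from $x$ to $y$ and a path from $y$ to $z$ contains a path from $x$ to $z$. This gives \eqref{eq:level}. Paths with one edge show that $\mb_g\ge a_g\ge0$.

For the second statement, note that $\lambda\ge a_{g'}\ge a_g$. For every path $x_0,\dots,x_k$, repeated use of \eqref{eq:level} yields
\[
\lambda(x_0,x_k)\ge\min_i\lambda(x_{i-1},x_i)\ge\min_i a_g(x_{i-1},x_i).\qedhere
\]
\end{proof}

For $x\ne y$ we write $d_g(x,y)=g(x)+g(y)-2\mb_g(x,y)$. By Lemma~\ref{lem:mb} we always have $d_g(x,y)\le D(x,y)+\eps$. The next lemma lets us draw conclusions about an unknown good tree from $g$ alone.

\begin{lemma}\label{lem:lag}
Let $T$ be a rooted tree of error at most $\eps$ with heights $h$. Let $g\le h$ and put $\lag=h-g$. Then for all $x\ne y$,
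\begin{enumerate}[(1),noitemsep]
\item $\lag(x)+\lag(y)\ge D(x,y)-\eps-d_g(x,y)$, and
\item $\lag(x)\ge g(y)-g(x)-D(x,y)-\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
The level function $\lambda$ of $T$ blocks $h$. So $\mb_g\le\lambda$ by Lemma~\ref{lem:mb}, and
\[
d_g(x,y)\ge g(x)+g(y)-2\lambda(x,y)=d_T(x,y)-\lag(x)-\lag(y).
\]
As $d_T(x,y)\ge D(x,y)-\eps$, this proves (1). Statement (2) follows from $h(x)\ge h(y)-d_T(x,y)\ge g(y)-D(x,y)-\eps$.
\end{proof}

\subsection{Chasing the optimal heights}\label{sec:strategy}

The \emph{minimally blocking strategy} has parameters $0<\gamma\le w$ and starts from a function $g=g_0\ge0$. In each round it computes $\mb_g$ and looks for an ordered pair $x\ne y$ such that
\begin{enumerate}[(a),noitemsep]
\item $d_g(x,y)<D(x,y)-\eps-w-\gamma$, or
\item $g(y)-g(x)>D(x,y)+\eps+\gamma$.
\end{enumerate}
If there is such a pair, it makes a \emph{chasing move}, which increases $g(x)$ by $\gamma$. It \emph{gives up} as soon as $g(x)>g_0(x)+w$ for some $x$. If there is no such pair, it \emph{succeeds}. There are at most $nw/\gamma+1$ rounds, so the running time is $O(n^3w/\gamma)$.

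\begin{lemma}\label{lem:success}
If the strategy succeeds, then the final $g$ yields a tree of error at most $\eps+(w+\gamma)/2$.
\end{lemma}
\begin{proof}
Put $\hat g=g+(w+\gamma)/4$. Since (b) fails for all pairs and $g\ge0$, we have $a_g(x,z)\le g(x)+\gamma/2$ for all $z\ne x$. Considering the first edge of a path, and using $\gamma\le w$, we get
\[
\mb_g(x,y)\le g(x)+\gamma/2\le\hat g(x).
\]
So Lemma~\ref{lem:build} applies to $\mb_g$ and $\hat g$. In the resulting tree, distinct points $x,y$ have distance $d_g(x,y)+(w+\gamma)/2$. Since (a) fails and $\mb_g$ blocks $g$,
\[
D(x,y)-\eps-(w+\gamma)\le d_g(x,y)\le D(x,y)+\eps,
\]
and the bound on the error follows.
\end{proof}

\begin{proposition}\label{prop:chase}
Suppose that some rooted tree of error at most $\eps$ has heights $h$ with $h-w\le g_0\le h$. Then the strategy succeeds.
\end{proposition}
\begin{proof}
We show that $0\le\lag\le w$ holds throughout. It holds at the start, and the upper bound is preserved because $g$ only grows. Consider a chasing move caused by the pair $(x,y)$. In case (a), Lemma~\ref{lem:lag}(1) gives $\lag(x)+\lag(y)>w+\gamma$. As $\lag(y)\le w$, it follows that $\lag(x)>\gamma$. In case (b), Lemma~\ref{lem:lag}(2) gives $\lag(x)>\gamma$ directly. In both cases $\lag(x)$ is still non-negative after the move.

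Hence $g\le h\le g_0+w$ at all times, and the strategy never gives up.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Put $\eta=\delta/3$ and fix a point $p$. Run the strategy with $w=2\eps$, $\gamma=\eta\eps$ and
\[
g_0(x)=\max\{0,\ D(p,x)-\eps\}.
\]
If $\eps\ge\opt(D)$, then an optimal tree rooted at $p$ satisfies $h-2\eps\le g_0\le h$. By Proposition~\ref{prop:chase} and Lemma~\ref{lem:success} we obtain a tree of error at most $(2+\eta/2)\eps$, in time $O(n^3/\eta)$. Lemma~\ref{lem:guess} gives the factor $(2+\eta/2)(1+\eta)\le2+\delta$.
\end{proof}

\subsection{Estimating heights by averages}\label{sec:avg}

One row of $D$ determines the heights only up to intervals of length $2\eps$, because its errors can have either sign. We now combine several rows in such a way that the average errors all have essentially the same sign.

Let $0<\eta\le1$ and $\gamma=\eta\eps$. Put $K=\lceil2\eta^{-2}\rceil\cdot\lceil\log_2(2n)\rceil$ and
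\[
\Lambda=\Bigl\{\tfrac12\bigl(D(b,p)+D(b,q)-D(p,q)\bigr)+i\gamma\ :\ b,p,q\in X,\ i\in\mathbb{Z},\ |i\gamma|\le5\eps\Bigr\}.
\]

\begin{definition}
An \emph{average} is a function $f\colon X\to\mathbb{R}$ of the form
\[
f(x)=\frac1K\sum_{j=1}^K\max\bigl\{D(x,a_j)-\alpha_j,\ D(x,b_j)-\beta_j\bigr\}
\]
with $a_j,b_j\in X$ and $\alpha_j,\beta_j\in\Lambda$.
\end{definition}

The averages depend only on $D$, $\eps$ and $\eta$. As $|\Lambda|=O(n^3/\eta)$, there are $(n/\eta)^{O(K)}$ of them, and we can list them all.

For the analysis, let $T$ be a reduced tree of error at most $\eps$. A location of $T$ is \emph{admissible} if it has distance at most $\eps$ from some node. The set $\Lambda$ contains all constants that we need for admissible roots.

\begin{lemma}\label{lem:grid}
Let $\rho$ be admissible, let $b\in X$ and let $0\le r\le\eps$. Then there is some $\beta\in\Lambda$ with $h_\rho(b)+r\le\beta\le h_\rho(b)+r+\gamma$.
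\end{lemma}
\begin{proof}
Let $v$ be a node with $d_T(\rho,v)\le\eps$. If $v$ carries a point, let $p=q$ be this point. Otherwise $T-v$ has three components, and each contains a leaf of $T$ and hence a point. In this case choose $p$ and $q$ from the two components that do not contain $b$, one from each. In both cases
\[
d_T(b,v)=\tfrac12\bigl(d_T(b,p)+d_T(b,q)-d_T(p,q)\bigr).
\]
So $h_\rho(b)$ differs from $\Gamma=\frac12(D(b,p)+D(b,q)-D(p,q))$ by at most $\eps+\frac32\eps$. The interval in the statement has length $\gamma$, and all its elements are within $\frac52\eps+r+\gamma\le5\eps$ of $\Gamma$. Hence it contains an element of $\Lambda$.
\end{proof}

\begin{definition}
A set $Y\subseteq X$ is \emph{visible} from a location $\rho$ if some average $f$ satisfies
\[
f(x)\le h_\rho(x)\ \text{ for all }x\in X\qquad\text{and}\qquad f(x)\ge h_\rho(x)-\eps-2\gamma\ \text{ for all }x\in Y.
\]
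\end{definition}

The first inequality is required on all of $X$ because the algorithm will not know $Y$.

Let $uv$ be an edge of $T$. It splits $X$ into the set $A$ of points on the side of $u$ and the set $B$ of points on the side of $v$. Both are non-empty, as $T$ is reduced. For a location $\rho$ on this edge, possibly one of its ends, and for $h=h_\rho$, we have
\begin{align}
D(x,y)&\le h(x)+h(y)+\eps&&\text{for all }x,y\in X,\label{eq:up}\\
D(x,y)&\ge h(x)+h(y)-\eps&&\text{for all }x\in A,\ y\in B.\label{eq:low}
\end{align}
Define
\[
M_\rho(x,y)=\max\{D(x,y)-h(x)-h(y),\ -\eps\}\qquad(x\in X,\ y\in B).
\]
By \eqref{eq:up}, all entries lie in $[-\eps,\eps]$. Let $\val(\rho)$ be the value of the zero-sum game with payoff matrix $M_\rho$, in which the maximiser chooses $x\in X$ and the minimiser chooses $y\in B$. Whichever player wins this game, we learn the heights on one side of the edge.

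\begin{lemma}\label{lem:game}
Let $\rho$ be an admissible location on the edge $uv$.
\begin{enumerate}[(1),noitemsep]
\item If $\val(\rho)\le0$, then $A$ is visible from $\rho$.
\item If $\val(\rho)\ge0$, then $B$ is visible from $\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
We sample from optimal mixed strategies, as in \cite{Alt94,LY94}. By Hoeffding's inequality \cite{Hoe63}, the mean of $K$ independent random variables with values in $[-\eps,\eps]$ exceeds its expectation by more than $\gamma$ with probability at most $\exp(-K\eta^2/2)\le1/(2n)$. The same holds for deviations downwards. So a union bound over at most $n$ pure strategies of the opponent leaves a positive probability that no such deviation occurs.

(1) By the minimax theorem, some distribution on $B$ has expected payoff at most $0$ against every $x\in X$. Sampling from it, we find $b_1,\dots,b_K\in B$ with
\[
\frac1K\sum_jM_\rho(x,b_j)\le\gamma\qquad\text{for all }x\in X.
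\]
By Lemma~\ref{lem:grid}, choose $\beta_j\in\Lambda$ with $h(b_j)+\gamma\le\beta_j\le h(b_j)+2\gamma$. The function
\[
f(x)=\frac1K\sum_j\bigl(D(x,b_j)-\beta_j\bigr)
\]
is an average, with $a_j=b_j$ and $\alpha_j=\beta_j$. For all $x\in X$ we have $f(x)-h(x)\le\frac1K\sum_jM_\rho(x,b_j)-\gamma\le0$. For $x\in A$, every summand of $f(x)$ is at least $h(x)-\eps-2\gamma$ by \eqref{eq:low}.

(2) Now some distribution on $X$ has expected payoff at least $0$ against every $y\in B$. Sampling from it, we find $b_1,\dots,b_K\in X$ with
\[
\frac1K\sum_jM_\rho(b_j,y)\ge-\gamma\qquad\text{for all }y\in B.
\]
Fix any $a\in A$. By Lemma~\ref{lem:grid}, choose $\alpha,\beta_j\in\Lambda$ such that $\alpha-h(a)$ and all $\beta_j-h(b_j)$ lie in $[\eps,\eps+\gamma]$. Put
\[
f(y)=\frac1K\sum_j\max\bigl\{D(y,a)-\alpha,\ D(y,b_j)-\beta_j\bigr\}.
\]
By \eqref{eq:up} we have $f\le h$ on $X$. For $y\in B$, using \eqref{eq:low} in the first line, we have
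\begin{align*}
D(y,a)-\alpha&\ge h(y)+(-\eps)-\eps-\gamma,\\
D(y,b_j)-\beta_j&\ge h(y)+\bigl(D(b_j,y)-h(b_j)-h(y)\bigr)-\eps-\gamma.
\end{align*}
So the $j$th summand of $f(y)$ is at least $h(y)+M_\rho(b_j,y)-\eps-\gamma$. Hence $f(y)\ge h(y)-\eps-2\gamma$.
\end{proof}

\subsection{Choosing the root}\label{sec:root}

Lemma~\ref{lem:game} does not let us choose which side is visible. We are, however, free to move the root.

\begin{proposition}\label{prop:root}
Let $T$ be a reduced tree of error at most $\eps$. There are a location $\rho$ of $T$ and a set $F$ of at most three averages such that the pointwise maximum $g_0$ of the zero function and the members of $F$ satisfies
\[
h_\rho-\eps-2\gamma\le g_0\le h_\rho.
\]
\end{proposition}
\begin{proof}
It suffices to find $\rho$ and at most three sets visible from $\rho$ that together contain all points of positive height.

Consider an edge $uv$ of length $L$, with sides $A$ and $B$ as above. For $0\le t\le L$ let $\rho_t$ be the location on this edge at distance $t$ from $v$, and put $\psi(t)=\val(\rho_t)$. The entries of $M_{\rho_t}$ are continuous in $t$, so $\psi$ is continuous.

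For $x\in A$ and $y\in B$ we have $h_{\rho_t}(x)+h_{\rho_t}(y)=d_T(x,y)$, so the entry $M_{\rho_t}(x,y)$ does not depend on $t$. For $x,y\in B$ we have $h_{\rho_t}(x)+h_{\rho_t}(y)\ge d_T(x,y)+2t$, so the entry equals $-\eps$ whenever $t\ge\eps$. It follows that $\psi(L')=\psi(L)$ for $L'=\min\{L,\eps\}$. There are two cases.

\smallskip
\emph{Case (i): some edge satisfies $\psi(0)>0>\psi(L)$.} Then $\psi(t)=0$ for some $t\in[0,L']$. The location $\rho_t$ is admissible, and by Lemma~\ref{lem:game} both $A$ and $B$ are visible from it.

\smallskip
\emph{Case (ii): every edge satisfies $\psi(0)\le0$ or $\psi(L)\ge0$.} All nodes are admissible, so Lemma~\ref{lem:game} applies at both ends of each edge. If $\psi(0)\le0$, then $A$ is visible from $v$, and we direct the edge towards $v$. Otherwise $B$ is visible from $u$, and we direct the edge towards $u$. In either case, the points on the side of the tail are visible from the head.

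A tree has fewer edges than nodes, so some node $\rho$ has no outgoing edge. It has at most three incident edges, and the far side of each is visible from $\rho$. All remaining points are carried by $\rho$ and have height zero.
\end{proof}

It remains to combine the two parts.

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Put $\eta=\delta/5$, $\gamma=\eta\eps$ and $w=\eps+2\gamma$. For every set of at most three averages, form $g_0$ as in Proposition~\ref{prop:root} and run the minimally blocking strategy. This takes time $(n/\eta)^{O(K)}$ in total.

If $\eps\ge\opt(D)$, then one of the runs succeeds, by Propositions~\ref{prop:root} and~\ref{prop:chase}. By Lemma~\ref{lem:success}, any successful run yields a tree of error at most
\[
\eps+\frac{\eps+3\gamma}{2}=\frac32(1+\eta)\eps.
\]
Lemma~\ref{lem:guess} gives the factor $\frac32(1+\eta)^2\le\frac32+\delta$.
\end{proof}

\section{A monotone strategy for tree-length}\label{sec:tl}

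Let $G$ be a connected undirected graph with distance function $\dist$. A \emph{tree decomposition} of $G$ is a tree whose nodes $t$ carry \emph{bags} $B_t\subseteq V(G)$, such that every edge lies in a bag and, for every vertex, the nodes whose bags contain it form a non-empty subtree. Its \emph{length} is the largest distance in $G$ between two vertices of one bag. The \emph{tree-length} $\tl(G)$ is the least length of a tree decomposition \cite{DG07}.

Here the strategy is literally one for cops, with the restriction that they must stay close to each other. For a robber component $R$, let $N(R)$ be the set of vertices outside $R$ that have a neighbour in $R$. The cops on $N(R)$ are \emph{tied} in the sense of \cite{KKRS14}, and we leave them in place. A new chaser is put as close to a fixed vertex as the tied cops allow. As in Proposition~\ref{prop:chase}, this keeps our moves below a bound given by an unknown optimal solution.

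\begin{theorem}\label{thm:tl}
Given a connected graph $G$, a tree decomposition of length at most $2\tl(G)$ can be computed in polynomial time.
\end{theorem}
\begin{proof}
Fix a vertex $s$ and an integer $\ell\ge0$. We create a root bag $\{s\}$ and process each component $R$ of $G-s$ as follows. Call $u\in R$ \emph{available} if $\dist(u,v)\le2\ell$ for all $v\in N(R)$. If no vertex is available, give up. Otherwise choose an available $u$ with $\dist(s,u)$ minimal, and attach the bag $N(R)\cup\{u\}$ below the bag at which $R$ arose. Then process the components $R'$ of $G[R]-u$ in the same way. Each vertex is chosen at most once, so this takes polynomial time.

Suppose that we never give up. Then every vertex is chosen, where $s$ counts as chosen at the root. An edge lies in the bag at which the later of its ends is chosen. Since $N(R')\subseteq N(R)\cup\{u\}$, every vertex of a bag other than the chosen one also lies in the parent bag. So we have built a tree decomposition. By induction from the root, its length is at most $2\ell$.

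We claim that we never give up if $\ell\ge\tl(G)$. Take a tree decomposition $(B_t)$ of length at most $\ell$, rooted at a bag that contains $s$. For a connected set $R$, the nodes whose bags meet $R$ form a subtree. Let $t(R)$ be its topmost node, and let $p(R)$ be the distance from $s$ to $B_{t(R)}$. Every path from $s$ to a vertex that occurs in a bag at or below $t(R)$ meets $B_{t(R)}$. This has two consequences.
\begin{enumerate}[(i),noitemsep]
\item Every path from $s$ to $N(R)$ meets $B_{t(R)}$.
\item If $R'\subseteq R$ is connected, then $t(R')$ is at or below $t(R)$, and so $p(R')\ge p(R)$.
\end{enumerate}
We show that every processed component $R$ satisfies the invariant
\[
\dist(s,v)\le p(R)+\ell\qquad\text{for all }v\in N(R).
\]
This is clear at the start, where $N(R)=\{s\}$. Suppose that it holds for $R$, and pick $u^*\in R\cap B_{t(R)}$. For $v\in N(R)$, a shortest path from $s$ to $v$ contains some $a\in B_{t(R)}$ by (i). Then $\dist(a,v)=\dist(s,v)-\dist(s,a)\le\ell$, and hence $\dist(u^*,v)\le2\ell$. So $u^*$ is available and we do not give up. Moreover, the chosen vertex $u$ satisfies $\dist(s,u)\le\dist(s,u^*)\le p(R)+\ell$. By (ii), the invariant passes to all components of $G[R]-u$. This proves the claim.

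To obtain the theorem, try $\ell=0,1,2,\dots$ and return the first decomposition found.
\end{proof}

\section{Conclusion}

\subsection{The Factors That Can Be Achieved}

Table~\ref{tab} compares our bounds with the earlier ones known to us. Theorems~\ref{thm:hard} and~\ref{thm:main} have the following consequence.

\begin{corollary}
Assume that NP is not contained in deterministic time $2^{(\log n)^{O(1)}}$. Then $3/2$ is both the infimum of the factors achievable in quasi-polynomial time and the supremum of the factors that are NP-hard, for fitting tree metrics in the maximum norm.
\end{corollary}

\begin{table}[h]
\centering
\begin{tabular}{llll}
\hline
Problem & Kind of bound & Before & Now\\
\hline
Fitting trees & polynomial time & $3$ \cite{ABFPT99} & $2+\delta$ (Theorem~\ref{thm:main})\\
 & quasi-polynomial time & $3$ \cite{ABFPT99} & $3/2+\delta$ (Theorem~\ref{thm:main})\\
 & NP-hard below & $9/8$ \cite{ABFPT99} & $3/2$ (Theorem~\ref{thm:hard})\\
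\hline
Tree-length & polynomial time & $3$ \cite{DG07} & $2$ (Theorem~\ref{thm:tl})\\
 & NP-hard below & $3/2$ \cite{Lok10} & unchanged\\
\hline
\end{tabular}
\caption{Approximation factors.}\label{tab}
\end{table}

\subsection{Future Work}

For polynomial time, the factors between $3/2$ and $2$ remain open. The only superpolynomial step of our second algorithm is the enumeration of averages. It would suffice to compute, in polynomial time, a list of functions one of which is as good as the function $g_0$ of Proposition~\ref{prop:root}. Alternatively, some factor in this range might require quasi-polynomial time under the Exponential Time Hypothesis. Our results also leave open the complexity of the factor $3/2$ itself.

For tree-length a gap between $3/2$ and $2$ remains as well. Proposition~\ref{prop:root} finds one root that serves the whole tree. An analogue for tree decompositions would probably have to make such a choice separately in different parts of the graph.

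\end{document}
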